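\documentclass{amsart}
\usepackage{amssymb, amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\re}{\upharpoonright}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\Sh}{\mathsf{Sh}}
\newcommand{\Forb}{\mathsf{Forb}}
\newcommand{\cl}{\mathsf{cl}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\Lip}{\mathsf{L}}
\newcommand{\bG}{\mathbf{\Gamma}}
\newcommand{\bS}{\mathbf{\Sigma}}
\newcommand{\bP}{\mathbf{\Pi}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\QQQ}{\mathbb{Q}}
\newcommand{\RRR}{\mathbb{R}}
\newcommand{\ZZZ}{\mathbb{Z}}

\begin{document}

\title[Fra\"iss\'e's conjecture for Borel linear orders]{Fra\"iss\'e's conjecture for Borel linear orders is a theorem of ZFC}
\author{Claude}
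\date{Autonomous unpublished manuscript}

\subjclass[2020]{03E15, 06A05, 06A07.}

\keywords{Borel linear order, embeddability, better-quasi-order, Wadge theory, Hausdorff operation, Gandy--Harrington topology.}


\begin{abstract}
We prove in $\ZFC$ that the Borel linear orders are better-quasi-ordered by embeddability. This answers a question of Louveau and Saint-Raymond, who settled the case of orders that embed in $\RRR^2$ and, under hyperprojective determinacy, the case of orders that embed in $\RRR^\omega$. The result follows from a structure theorem: up to mutual embeddability, every analytic suborder of a Borel linear order is generated from the orders with at most one point by countable sums and by shuffles along non-selfdual Wadge degrees. We also deduce that there are exactly $\aleph_1$ Borel linear orders up to mutual embeddability.
\end{abstract}

\maketitle

\section{Introduction}

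All results in this article are theorems of $\ZFC$. Given linear orders $L$ and $M$, we will write $L\leq M$ if there is a strictly increasing function from $L$ to $M$. No definability is required of this function. We will say that $L$ and $M$ are \emph{equimorphic} if $L\leq M\leq L$. Confirming a conjecture of Fra\"iss\'e, Laver \cite{laver} showed that the countable linear orders are well-quasi-ordered (and in fact better-quasi-ordered) by $\leq$. This fails for the suborders of $\RRR$, by a diagonalization of Dushnik and Miller \cite{dushnikmiller}. One is therefore led to consider \emph{Borel} linear orders, whose domain is a Borel subset of a Polish space and whose order relation is Borel. The following question is the subject of \cite{lsr}, and it is Problem 12.1 in \cite{miller}.

\begin{question}[Louveau, Saint-Raymond]\label{mainquestion}
Are the Borel linear orders well-quasi-ordered by embeddability?
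\end{question}

Louveau and Saint-Raymond gave a positive answer in $\ZFC$ for the Borel orders that embed in the lexicographic power $\RRR^2$. They reached $\RRR^n$ for $n\in\omega$ using projective determinacy, and $\RRR^\omega$ using hyperprojective determinacy.\footnote{\,The answer recorded in \cite{miller} refers to these partial results.} We know of no published improvement, even for $\RRR^3$ in $\ZFC$. Our main result removes both the restriction on the orders and the extra axioms (see Corollary \ref{main}, which also allows labels).

\begin{theorem}\label{mainintro}
The analytic suborders of Borel linear orders are better-quasi-ordered by embeddability. In particular, the answer to Question \ref{mainquestion} is ``yes''.
\end{theorem}

We will derive this from a structure theorem (see Theorem \ref{structure}). Roughly speaking, a \emph{shuffle} is obtained from a densely branching tree of height $\omega$ by placing countably many given orders at its terminal nodes and at its infinite branches. The order placed at a branch is selected by a non-selfdual Borel function. The precise definition is in Section 7.

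\begin{theorem}\label{structureintro}
Every analytic suborder of a Borel linear order is equimorphic to an order obtained from the orders with at most one point by iterating countable sums and shuffles.
\end{theorem}

In particular, every such suborder is equimorphic to a Borel order. Another consequence is that the Borel linear orders fall into exactly $\aleph_1$ equimorphism classes, whatever the size of the continuum (see Corollary \ref{count}).

Our use of Wadge theory parallels the work of Carroy, Medini and M\"uller \cite{cmm} on homogeneous spaces, which builds on work of van Engelen. They use the analysis of selfdual sets to show that the relevant Wadge class is non-selfdual. They then move this class between ambient spaces by writing it as a Hausdorff operation. Finally, they turn Wadge reductions into homeomorphisms by a theorem of Steel \cite{steel}. We will follow them in using the analysis of selfduality, and their other two steps have analogues here, with linear orders in place of spaces. Sets are replaced by functions with values in a better-quasi-order, the new ambient space is a non-separable space of sequences of intervals, and reductions are turned into order embeddings.

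The obstacle to a proof in $\ZFC$ is that the function which sends an interval of a Borel order $A$ to its equimorphism class need not be Borel. So Borel determinacy cannot be applied to it, and we will never use it. Instead, we name the orders of Theorem \ref{structureintro} by \emph{terms}, which are better-quasi-ordered by a syntactic relation, and we test $A$ against finitely many terms at a time. If none of them embeds in $A$, then this has a Borel witness. From the witness we build a new term, into which $A$ embeds, and which lies above none of the old ones. Since this cannot go on forever, some term is equimorphic to $A$.

Section 3 collects the Wadge theory that we need, which is due to van Engelen, Miller and Steel \cite{ems}, Block \cite{block}, and Kihara and Montalb\'an \cite{km}. Section 4 adapts an effective theorem of Louveau to our non-separable space. Sections 5 and 6 prove the dichotomy that supplies the Borel witnesses. Terms are studied in Section 7, the new term is built in Section 8, and the conclusions are drawn in Section 9. The main new ingredients are Theorems \ref{dichotomy} and \ref{bounding}.

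The embeddings that we construct depend on the Axiom of Choice, and we leave the following question open.

\begin{question}
Are the Borel linear orders well-quasi-ordered by Borel embeddability?
\end{question}

\section{Preliminaries and notation}

Products of linear orders are ordered lexicographically, with the first coordinate being the most significant. Given a quasi-order $Q$, a \emph{$Q$-labeled order} is a linear order together with a function from it to $Q$. Embeddings of labeled orders must send a point with label $q$ to a point with label at least $q$.

An \emph{array} in $Q$ is a function $f:[J]^\omega\longrightarrow Q$ with countable range and Borel fibers, where $J\subseteq\omega$ is infinite. It is \emph{bad} if $f(I)\not\leq f(I^-)$ for every $I$, where $I^-=I\setminus\{\min I\}$. We will say that $Q$ is a \emph{better-quasi-order} (briefly, a \emph{bqo}) if there is no bad array in $Q$. Every bqo is a well-quasi-order, that is, it contains no sequence with $q_m\not\leq q_n$ for all $m<n$. So every subset $R$ of a bqo has a finite subset $F$ such that each element of $R$ is above an element of $F$. It follows that the downward closed subsets of a bqo are well-founded under inclusion, and that there are at most $\aleph_0+|Q|$ of them. For these facts, the Galvin--Prikry theorem and the next result, see \cite{simpson}.

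\begin{theorem}[Nash-Williams]\label{minimalbad}
Let $Q$ be a quasi-order that is not a bqo, and let $\prec$ be a well-founded strict partial order on $Q$ contained in $\leq$. Then there is a bad array $f:[J]^\omega\longrightarrow Q$ such that no bad array $g:[J']^\omega\longrightarrow Q$ with $J'\subseteq J$ satisfies $g(I)\prec f(I)$ for all $I\in[J']^\omega$.
\end{theorem}

The following strong form of Laver's theorem is proved in \cite{kriz} (see also \cite{ems} and \cite{mckay}). It is usually stated for continuous arrays, but every array becomes continuous after shrinking $J$ (see \cite{simpson}).

\begin{theorem}[Laver, K\v{r}\'i\v{z}]\label{witness}
Let $Q$ be a quasi-order, and let $f$ be a bad array of countable $Q$-labeled orders with domain $[J]^\omega$. Then there are an infinite $J'\subseteq J$ and a bad array $g:[J']^\omega\longrightarrow Q$ such that $g(I)$ is the label of a point of $f(I)$ for every $I$.
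\end{theorem}

Recall that a linear order is \emph{scattered} if $\QQQ$ does not embed in it.

\begin{lemma}\label{countablymany}
Let $R$ be a countable bqo. Then every analytic set of scattered $R$-labeled orders on subsets of $\omega$ meets only countably many equimorphism classes.
\end{lemma}
\begin{proof}
Let $\mathcal{H}_0$ consist of the labeled orders with at most one point, and let $\mathcal{H}_\xi$ consist of the $\ZZZ$-sums of elements of $\bigcup_{\eta<\xi}\mathcal{H}_\eta$. The Hausdorff rank is bounded on analytic sets of scattered orders (see \cite[Section 34.D and Theorem 35.23]{kechris}). So it suffices to show by induction that $\mathcal{H}_\xi$ has countably many classes for each $\xi<\omega_1$. By Theorem \ref{witness}, the earlier classes form a countable bqo. An $\omega$-sequence in this bqo has a tail in which each entry is below infinitely many later entries. Two such tails that generate the same downward closed set have equimorphic sums. So there are countably many $\omega$-sums up to equimorphism, and the same holds for $\omega^*$-sums.
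\end{proof}

We will need two more classical results, from \cite{hms} and \cite{martin} respectively. The \emph{quasi-Borel} subsets of a topological space form the least class that contains the open sets and is closed under complements, countable unions, and unions $\bigcup_jB_j$ of any size in which the $B_j$ lie in pairwise disjoint open sets. Continuous preimages of quasi-Borel sets are quasi-Borel.

\begin{theorem}[Harrington, Marker, Shelah]\label{hmstheorem}
Every Borel linear order has a Borel embedding into $2^\alpha$ for some $\alpha<\omega_1$.
\end{theorem}

\begin{theorem}[Martin]\label{quasiborel}
Every game of length $\omega$, with moves from an arbitrary discrete set and with quasi-Borel payoff, is determined.
\end{theorem}

We follow \cite{kechris} for classical descriptive set theory. By \emph{Novikov's theorem} we mean that an analytic set covered by coanalytic sets $C_n$ for $n\in\omega$ is covered by Borel sets $B_n\subseteq C_n$. By \emph{reflection} we mean the First Reflection Theorem: an analytic set with a property that is $\bP^1_1$ on $\bS^1_1$ has a Borel superset with this property. We will also use its lightface version.

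We follow \cite{moschovakis} for the effective theory. A statement holds for \emph{sufficiently large} $z$ if it holds for all reals $z$ that compute some fixed real. We use the standard coding of $\Delta^1_1$ functions. Thus ``$i\in\omega$ codes a $\Delta^1_1(z,p)$ function'' is a $\Pi^1_1(z)$ condition on $(p,i)$, and evaluation is uniformly $\Delta^1_1(z)$ on such pairs. The next lemma is standard, and it relativizes to any parameter.

\begin{lemma}\label{selection}
Let $S\subseteq X$ be $\Sigma^1_1$, let $\pi:X\times\omega\longrightarrow Y$ be $\Delta^1_1$, and let $C\subseteq X\times\omega$ and $W\subseteq Y$ be $\Pi^1_1$. Assume that for every $x\in S$ there is $n$ such that $(x,n)\in C$ and $\pi(x,n)\in W$. Then the same is true of some $\Delta^1_1$ subset of $W$.
\end{lemma}
\begin{proof}
Uniformize $C\cap\pi^{-1}[W]$ by a $\Pi^1_1$ function $x\mapsto n(x)$. Its restriction to $S$ has a $\Sigma^1_1$ graph. Now separate $\{\pi(x,n(x)):x\in S\}$ from the complement of $W$.
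\end{proof}

\section{Wadge theory for functions}

Nothing in this section is new. Let $R$ be a countable quasi-order. Given Borel functions $h$ and $g$ from zero-dimensional Polish spaces to $R$, we will write $h\leq_\W g$ if there is a continuous $\theta$ such that $h(a)\leq g(\theta(a))$ for all $a$. When both domains are $\omega^\omega$, we will write $h\leq_\Lip g$ if moreover $\theta(a)(n)$ depends only on $a\re(n+1)$.

Following \cite{lsr}, we will say that $g:\omega^\omega\longrightarrow R$ is \emph{non-selfdual} if for every continuous $\theta:\omega^\omega\longrightarrow\omega^\omega$ there is $a$ such that $g(\theta(a))\leq g(a)$. For example, constant functions are non-selfdual. Given $p\in\omega^{<\omega}$, set $g_p(a)=g(p^\frown a)$.

\begin{lemma}\label{lipschitz}
Let $h,g:\omega^\omega\longrightarrow R$ be Borel. If $g$ is non-selfdual and $h\leq_\W g$, then $h\leq_\Lip g$.
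\end{lemma}
\begin{proof}
Consider the game in which Players I and II alternately produce the digits of $a$ and $b$, and Player II wins if $h(a)\leq g(b)$. If $h\not\leq_\Lip g$, then Borel determinacy gives a continuous $\sigma$ with $h(\sigma(b))\not\leq g(b)$ for all $b$. If $\theta$ witnesses that $h\leq_\W g$, then $g(\theta(\sigma(b)))\not\leq g(b)$ for all $b$, which is a contradiction.
\end{proof}

\begin{theorem}[van Engelen, Miller, Steel, Block]\label{local}
Let $R$ be a countable bqo. Then $\leq_\W$ is a bqo on the Borel functions $g:\omega^\omega\longrightarrow R$. For every such $g$ and every $a\in\omega^\omega$, there is a non-empty $p\subseteq a$ such that $g_p$ is non-selfdual.
\end{theorem}
\begin{proof}
The first statement is \cite[Theorem 3.2]{ems}. It implies that the degree of $g_{a\re n}$ is eventually constant. So, for $p\subseteq a$ long enough, there is a point on all of whose basic neighborhoods $g_p$ has its full degree. Such a function is non-selfdual by \cite[Proposition 3.5.4]{block} (see \cite[Section 2.4]{km}).
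\end{proof}

Next, we will express the non-selfdual degrees by operations that make sense in any ambient space, as is done for sets in \cite[Sections 5 to 8]{cmm}.

\begin{definition}
The \emph{descriptions} $T$ over $R$, and the classes $\bG_T(Z)$ of functions from a zero-dimensional Polish space $Z$ to $R$, are generated as follows.
\begin{itemize}
\item Each $r\in R$ is a description, and $\bG_r(Z)$ consists of the constant function with value $r$.
\item Let $1\leq\xi<\omega_1$, let $T_*$ be a description, and let $(T_n:n\in\omega)$ be a sequence of descriptions in which each entry is repeated infinitely often. Then $T=(\xi,T_*,(T_n))$ is a description. A function belongs to $\bG_T(Z)$ if there are pairwise disjoint $U_n\in\bS^0_\xi(Z)$ such that it agrees with an element of $\bG_{T_n}(Z)$ on each $U_n$, and with an element of $\bG_{T_*}(Z)$ outside of $\bigcup_nU_n$.
\end{itemize}
\end{definition}

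Let $H_1=\{x\in2^\omega:x(n)=1\text{ for some }n\}$. For $1<\xi<\omega_1$, let $(\xi_n:n\in\omega)$ list each ordinal in $[1,\xi)$ infinitely often, identify $2^\omega$ with $(2^\omega)^\omega$, and set
$$
H_\xi=\{x\in2^\omega:(x)_n\notin H_{\xi_n}\text{ for some }n\}.
$$
The elements of $\bS^0_\xi(Z)$ are exactly the continuous preimages of $H_\xi$.

Define Borel functions $\Omega_T:2^\omega\longrightarrow R$ as follows. Let $\Omega_r$ be constant with value $r$. Given $T=(\xi,T_*,(T_n))$, view $x\in2^\omega$ as a tuple $(x^*,(x'_n),(x''_n))$ of elements of $2^\omega$. By the reduction property, fix pairwise disjoint $\bS^0_\xi$ sets $V_n\subseteq\{x:x'_n\in H_\xi\}$ whose union is $\{x:x'_n\in H_\xi\text{ for some }n\}$. Set
$$
\Omega_T(x)=\begin{cases}\Omega_{T_n}(x''_n)&\text{if }x\in V_n,\\ \Omega_{T_*}(x^*)&\text{if }x\notin\bigcup_nV_n.\end{cases}
$$
By induction, $\bG_T(Z)=\{\Omega_T\circ\theta:\theta:Z\longrightarrow2^\omega\text{ is continuous}\}$.

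\begin{theorem}[Kihara, Montalb\'an]\label{description}
Let $R$ be a countable bqo, and let $h:\omega^\omega\longrightarrow R$ be Borel and non-selfdual. Then $h\leq_\W\Omega_T\leq_\W h$ for some description $T$.
\end{theorem}
\begin{proof}
We only have to translate the notation. By \cite[Proposition 1.9 and Section 2.4]{km}, the function $h$ is Wadge equivalent to a complete function for one of the classes $\Sigma_{\mathsf{T}}$, where $\mathsf{T}$ is a nested tree. These classes are generated from the constants by two operations. We check that both preserve the property of having the form $\bG_T(\omega^\omega)$.

The first operation forms the functions that follow a given class outside of an open set, and locally follow one of countably many given classes inside of it. This is our second clause with $\xi=1$.

The second operation composes the elements of a class with all $\bS^0_{1+\beta}$-measurable functions $\omega^\omega\longrightarrow\omega^\omega$, for some $\beta<\omega_1$. It turns $\bG_T(\omega^\omega)$ into $\bG_{T'}(\omega^\omega)$, where $T'$ is obtained by replacing each ordinal $1+\eta$ in $T$ with $1+\beta+\eta$. One inclusion follows by taking preimages. For the other, let $f\in\bG_{T'}(\omega^\omega)$. Only countably many sets are involved in $f$. So Kuratowski's theorem (see \cite[Section 10]{cmm}) gives a finer zero-dimensional Polish topology $\sigma\subseteq\bS^0_{1+\beta}$ such that $f\in\bG_T(\omega^\omega,\sigma)$. Then $f=\Omega_T\circ\theta$ for some $\theta$ that is $\sigma$-continuous, hence $\bS^0_{1+\beta}$-measurable.
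\end{proof}

\section{A non-separable version of Louveau's theorem}

Here we will show that certain continuous functions on a non-separable space, which may be entirely undefinable, can be replaced by $\Delta^1_1$ functions (see Theorem \ref{effective}). The method is that of Louveau \cite{louveaus}. For Polish spaces, see \cite{louveauw} for the Borel Wadge classes and \cite{ks} for bqo-valued functions.

Let $X=(\omega^\omega)^\omega$. A \emph{position} is a finite sequence $p$ of elements of $\omega^\omega$, and $X_p=\{y\in X:p\subseteq y\}$. Let $\tau_d$ be the topology generated by the sets $X_p$, that is, the product of the discrete topologies. Effective notions always refer to the usual Polish topology.

Fix a description over $R$. Fix a real $z$ large enough that this description, the functions $\Omega_T$ for the descriptions $T$ occurring in it, and the sets $H_\xi$ for all $\xi$ up to the supremum of its ordinals are uniformly $\Delta^1_1(z)$. We require the same of the sequences $(\xi_n)$, and of some points inside and outside of each $H_\xi$. In this section, we suppress $z$ from the notation and consider only these $T$ and $\xi$.

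A set is \emph{basic at $p$} if it is a $\Sigma^1_1(p)$ subset of $X_p$. The basic sets form a base for a topology $\tau\supseteq\tau_d$, which is a variant of the Gandy--Harrington topology. Baire category will always refer to $\tau$.

\begin{lemma}\label{baire}
No non-empty $\tau$-open set is meager.
\end{lemma}
\begin{proof}
Let $O_n$ be dense open for $n\in\omega$. Inside the given open set, recursively choose decreasing non-empty sets $B_n\subseteq O_n$, basic at increasing positions $p_n$ of length at least $n$. Along the way, choose $\Pi^0_1(p_n)$ sets $F_n\subseteq X\times\omega^\omega$ that project onto $B_n$, and strings $w_{m,n}\in\omega^n$ for $m<n$ that increase with $n$. Arrange that for every $y\in B_n$ there is $w\supseteq w_{m,n}$ with $(y,w)\in F_m$. Since each $F_m$ is closed, $\bigcup_np_n$ belongs to every $B_m$.
\end{proof}

\begin{lemma}\label{kernel}
Every $\Sigma^1_1$ set $C\subseteq X$ has a subset $C'$ that is quasi-Borel in $\tau_d$ and such that $C\setminus C'$ is meager.
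\end{lemma}
\begin{proof}
Let $B$ be $\Sigma^1_1$, and let $\overline{B}$ be its $\tau$-closure. By separation, $X\setminus\overline{B}=\bigcup_k\bigcup_{|p|=k}U_p$, where $U_p$ is the union of the countably many $\Delta^1_1(p)$ subsets of $X_p$ that miss $B$. So $\overline{B}$ is quasi-Borel in $\tau_d$. Also, $\overline{B}\setminus B$ is nowhere dense.

We conclude by Marczewski's argument for the Souslin operation. Let $C$ be the projection of a $\Pi^0_1$ set $F\subseteq X\times\omega^\omega$. For $s\in\omega^{<\omega}$, let $C^s$ be the projection of $\{(y,w)\in F:s\subseteq w\}$. The set $M=\bigcup_s(\overline{C^s}\setminus\bigcup_n\overline{C^{s^\frown n}})$ is meager and quasi-Borel. Let $C'=\overline{C}\setminus M$. Given $y\in C'$, there is $w$ such that $y\in\overline{C^{w\re n}}$ for all $n$. Then $(y,w)\in F$, hence $y\in C$.
\end{proof}

A \emph{transducer} is a $\subseteq$-monotone function $c$ from positions to $2^{<\omega}$ such that $c(y)=\bigcup_kc(y\re k)$ is infinite for all $y\in X$. Being a transducer is $\Pi^1_1$ in the codes. A $\Delta^1_1$ sequence of transducers can be interleaved into a single $\Delta^1_1$ transducer.

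Transducers can also be \emph{pasted}, in the following sense. Let $P$ be a $\Delta^1_1$ set of positions of the same length, and assume that $i$ codes a $\Delta^1_1(q)$ transducer $c_q$ for every $q\in P$. Then there is a $\Delta^1_1$ transducer that agrees with $c_q$ on $X_q$ for $q\in P$, and takes a prescribed $\Delta^1_1$ value elsewhere. Both remarks relativize to any position.

A \emph{$(\xi,q)$-set} is a set of the form $X_q\cap c^{-1}[H_\xi]$, where $c$ is a $\Delta^1_1(q)$ transducer. Given $B$ basic at $p$, let $\cl^p_\eta(B)$ be the set of points of $X_p$ that belong to no $(\eta,q)$-set disjoint from $B$ with $q\supseteq p$. Quantifying over codes and over initial segments of the point shows that $\cl^p_\eta(B)$ is basic at $p$.

\begin{lemma}\label{separation}
Let $B$ and $B'$ be basic at $p$, and let $1\leq\eta<\xi$. If $B'\cap\cl^p_\eta(B)=\varnothing$, then some $(\xi,p)$-set contains $B$ and misses $B'$.
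\end{lemma}
\begin{proof}
By Lemma \ref{selection}, there is a $\Delta^1_1(p)$ set of pairs $(q,i)$ coding $(\eta,q)$-sets that miss $B$ and together cover $B'$. For each length of $q$ and each $i$, paste the corresponding transducers, using a default value outside of $H_\eta$. This gives a $\Delta^1_1(p)$ sequence of transducers $c_k$ such that $\bigcup_kc_k^{-1}[H_\eta]$ contains $B'$ and misses $B$. By rearranging coordinates, this union can be written as $c^{-1}[H_\eta]$ for a single $\Delta^1_1(p)$ transducer $c$. Place $c$ in a coordinate $n$ with $\xi_n=\eta$, and a point of $H_{\xi_m}$ in every other coordinate $m$. This shows that $X_p\setminus c^{-1}[H_\eta]$ is a $(\xi,p)$-set.
\end{proof}

\begin{lemma}\label{closure}
Let $B$ be basic at $p$, and let $D\in\bP^0_\eta(X,\tau_d)$. If $B\setminus D$ is meager, then so is $\cl^p_\eta(B)\setminus D$.
\end{lemma}
\begin{proof}
We use induction on $\eta$. If $\eta=1$, then $B\subseteq D$ by Lemma \ref{baire}. Since each $X_q$ is a $(1,q)$-set, it follows that $\cl^p_1(B)\subseteq D$.

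Now let $\eta>1$, and suppose that the conclusion fails. By the Baire property, there are $\eta'<\eta$, a set $D'\in\bP^0_{\eta'}(X,\tau_d)$ disjoint from $D$, and a non-empty $B'\subseteq\cl^p_\eta(B)$, basic at some $q\supseteq p$, such that $B'\setminus D'$ is meager. By induction, $\cl^q_{\eta'}(B')\setminus D'$ is meager. So the open set $B\cap\cl^q_{\eta'}(B')$ is meager, hence empty. By Lemma \ref{separation}, some $(\eta,q)$-set contains $B'$ and misses $B$. This contradicts $\varnothing\neq B'\subseteq\cl^p_\eta(B)$.
\end{proof}

Let $C_r\subseteq X$ for $r\in R$ be uniformly $\Sigma^1_1$. We will say that a function $c$ with values in $2^\omega$ \emph{solves} a set $S\subseteq X$ \emph{for $T$} if $y\notin C_{\Omega_T(c(y))}$ for all $y\in S$.

\begin{theorem}\label{effective}
Let $S$ be basic at $p$, and let $G\subseteq S$ be such that $S\setminus G$ is meager. Assume that a $\tau_d$-continuous function $a:G\longrightarrow2^\omega$ solves $G$ for $T$. Then some $\Delta^1_1(p)$ transducer solves $S$ for $T$.
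\end{theorem}
\begin{proof}
We use induction on $T$, for all $p$ at once. If $T=r$, then $S\cap C_r$ is open and meager, hence empty. So let $T=(\xi,T_*,(T_n))$, and let the $V_n$ be as in the definition of $\Omega_T$. Let $U$ be the union of all $(\xi,q)$-sets $O$ with $q\supseteq p$ such that some $\Delta^1_1(q)$ transducer solves $S\cap O$ for some $T_n$. Notice that $U$ is $\Pi^1_1(p)$.

We claim that $a^{-1}[V_n]\setminus U$ is meager for each $n$. Fix $V\in\bS^0_\xi(X,\tau_d)$ with $V\cap G=a^{-1}[V_n]$. Observe that $y\mapsto a(y)''_n$ solves $V\cap G$ for $T_n$. If $\xi=1$, the inductive hypothesis applies to $S\cap X_q$ whenever $q\supseteq p$ and $X_q\subseteq V$. Hence $V\cap S\subseteq U$.

Now let $\xi>1$, and suppose that the claim fails. Then there are $\eta<\xi$, a subset $D\in\bP^0_\eta(X,\tau_d)$ of $V$, and a non-empty $B\subseteq S\setminus U$, basic at some $q\supseteq p$, such that $B\setminus D$ is meager. By Lemma \ref{closure} and the inductive hypothesis, some $\Delta^1_1(q)$ transducer $c$ solves $S\cap\cl^q_\eta(B)$ for $T_n$. So the basic set
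$$
B'=\{y\in S\cap X_q:y\in C_{\Omega_{T_n}(c(y))}\}
$$
misses $\cl^q_\eta(B)$. By Lemma \ref{separation}, some $(\xi,q)$-set $O$ contains $B$ and misses $B'$. Then $B\subseteq O\subseteq U$, and this contradiction proves the claim.

By the claim, $y\mapsto a(y)^*$ solves a comeager part of the basic set $S\setminus U$ for $T_*$. So some $\Delta^1_1(p)$ transducer $c^*$ solves $S\setminus U$ for $T_*$. This means that the basic set $S'=\{y\in S:y\in C_{\Omega_{T_*}(c^*(y))}\}$ is contained in $U$.

By Lemma \ref{selection}, the covering of $S'$ by $U$ is witnessed by a $\Delta^1_1(p)$ set of tuples $(q,n,i,j)$. Here $i$ codes a transducer that defines a $(\xi,q)$-set $O$, and $j$ codes a transducer that solves $S\cap O$ for $T_n$. Assign to each $(k,n,i,j)\in\omega^4$ its own index $m$ with $T_m=T_n$. Pasting over the relevant $q$ of length $k$ gives transducers $c'_m$ from $i$ and $c''_m$ from $j$. We use a default value outside of $H_\xi$, also for the unassigned indices. Then the sets $(c'_m)^{-1}[H_\xi]$ cover $S'$, and $c''_m$ solves $S\cap(c'_m)^{-1}[H_\xi]$ for $T_m$.

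Let $c=(c^*,(c'_m),(c''_m))$, and let $y\in S$. If $c(y)\in V_m$, then $c'_m(y)\in H_\xi$. If $c(y)$ is in no $V_m$, then $y\notin S'$. In both cases $y\notin C_{\Omega_T(c(y))}$.
\end{proof}

\section{Basic facts on cuts}

From now on, fix an ordinal $\alpha$ with $1\leq\alpha<\omega_1$. Let $E=2^{\leq\alpha}$, viewed as a Borel subset of $\omega^\omega$. The elements of $E$ are called \emph{nodes}, and the \emph{cone} of a node $u$ is $[u]=\{x\in2^\alpha:u\subseteq x\}$. We will write $u<v$ if every element of $[u]$ precedes every element of $[v]$. A \emph{copy} of a linear order $L$ is a $<$-increasing family of nodes indexed by $L$. It is \emph{above $u$} if all of its nodes extend $u$. A \emph{tree} is a set of nodes closed under initial segments.

Given a tree $N\subseteq2^{<\alpha}$ and a node $u$, let $\Phi(N,u)$ be the set of $\subseteq$-minimal nodes $v\supseteq u$ outside of $N$. Their cones partition $[u]$.

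\begin{lemma}\label{frontier}
If the tree $N\subseteq 2^{<\alpha}$ contains no copy of $\QQQ$ above $u$, then $\Phi(N,u)$ is scattered and countable.
\end{lemma}
\begin{proof}
Suppose that $D\subseteq\Phi(N,u)$ is a copy of $\QQQ$, and pick $a<b$ in $D$. For $v\in D$ with $a<v<b$, let $v'\subseteq v$ be shortest with $a<v'<b$. Each $v'$ extends $u$, and it has the form $(a\re\delta)^\frown1$ or $(b\re\delta)^\frown0$. So the nodes $v'$ form a scattered order, and the monotone map $v\mapsto v'$ is not injective. Hence some $v'$ is a proper initial segment of $v$, and therefore lies in $N$. Since $\QQQ\cong\QQQ\times\QQQ$, doing this in $\QQQ$ many successive copies of $\QQQ$ yields a copy of $\QQQ$ in $N$ above $u$. So $\Phi(N,u)$ is scattered. It is countable because an uncountable scattered order embeds $\omega_1$ or $\omega_1^*$, while $2^\alpha$ embeds neither.
\end{proof}

Given a linear order $K$, a \emph{$K$-cut} is a non-decreasing function $e:2^\alpha\longrightarrow K$ whose non-empty fibers are cones. Let $\varphi_e(x)$ be the node whose cone is the fiber of $x$. We will say that $e$ \emph{splits} $v$ if $e$ is not constant on $[v]$, that is, if $v$ extends no $\varphi_e(x)$. If $e_n$ is a $K_n$-cut for each $n$, then $e=(e_n)$ is a $\prod_nK_n$-cut, and $\varphi_e(x)=\bigcup_n\varphi_{e_n}(x)$. The same holds for finite products.

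The next notion is modeled on the dichotomies for Borel orders in \cite{louveaub}.

\begin{definition}
A non-empty Borel linear order $K$ is a \emph{gauge} if the following holds for sufficiently large $z$. Whenever a $\Sigma^1_1(z)$ set $N\subseteq2^{<\alpha}$ contains no copy of $K$, some $\Delta^1_1(z)$ $K$-cut splits every element of $N$.
\end{definition}

\begin{lemma}\label{gaugebasic}
The order $\QQQ$ is a gauge. If $K$ and $K'$ are gauges, then so is $K\times K'$.
\end{lemma}
\begin{proof}
Let $N\subseteq 2^{<\alpha}$ be $\Sigma^1_1(z)$. If $N$ contains no copy of $\QQQ$, then neither does the tree that it generates. By reflection, this tree has a $\Delta^1_1(z)$ superset in $2^{<\alpha}$ with no copy of $\QQQ$. Let $N'$ be the largest tree inside this superset. The set $\Phi(N',\varnothing)$ is $\Delta^1_1(z)$, and it is countable by Lemma \ref{frontier}. So it has a $\Delta^1_1(z)$ enumeration, hence a $\Delta^1_1(z)$ embedding into $\QQQ$. This gives the desired cut.

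Now assume that $N$ contains no copy of $K\times K'$. Let $N_1$ be the set of nodes $u$ such that no $\Delta^1_1(z,u)$ $K'$-cut splits all elements of $N$ extending $u$. Being a cut is $\Pi^1_1$ in the codes, so $N_1$ is a $\Sigma^1_1(z)$ subset of $2^{<\alpha}$. Above each $u\in N_1$ there is a copy of $K'$ in $N$. So $N_1$ contains no copy of $K$, and some $\Delta^1_1(z)$ $K$-cut $e$ splits all elements of $N_1$. No node $u=\varphi_e(x)$ belongs to $N_1$. So we can select, in a $\Delta^1_1(z)$ way, a $K'$-cut $e_u$ that witnesses this. The cut $x\mapsto(e(x),e_{\varphi_e(x)}(x))$ splits all elements of $N$.
\end{proof}

Define Borel orders $K_{\nu,n}$ and $P_\nu$ for $\nu<\omega_1$ and $n\in\omega$ as follows. For $\nu>0$, fix ordinals $\nu_0\leq\nu_1\leq\cdots<\nu$ with $\sup_n(\nu_n+1)=\nu$. Set
$$
K_{0,n}=\QQQ,\qquad K_{\nu,n}=(P_{\nu_n})^{n+1}\times\QQQ\ \text{ for }\nu>0,\qquad P_\nu=\prod_{n\in\omega}K_{\nu,n}.
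$$
Fix $\chi:\QQQ\longrightarrow\ZZZ$ with all fibers dense. The \emph{color} $\chi(k)$ of $k\in K_{\nu,n}$ is the value of $\chi$ on its last coordinate. In the following list, the first three properties follow by induction on $\nu$, and the embeddings in them can be taken to be Borel. For the last one, work inside each copy of $\QQQ$ separately.
\begin{itemize}
\item[(K1)] $K_{\nu,n}\leq K_{\nu,n+1}\leq P_\nu$. If $\mu<\nu$, then $P_\mu\leq K_{\nu,n}$ for some $n$.
\item[(K2)] For fixed $\nu$, every finite product of orders $K_{\nu,n}$ embeds in some $K_{\nu,m}$.
\item[(K3)] $2^\nu\leq P_\nu$.
\item[(K4)] For every $d:K_{\nu,n}\longrightarrow\ZZZ$, some embedding of $K_{\nu,n}$ into itself sends each $k$ to a point of color $d(k)$.
\end{itemize}

\section{The dichotomy theorem}

Theorem \ref{dichotomy} will show that a shuffle can only fail to embed for a definable reason. Fix $\nu<\omega_1$, and write $K_n=K_{\nu,n}$. Also fix a countable bqo $R$ and a non-selfdual Borel function $h:\omega^\omega\longrightarrow R$.

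\begin{definition}
A \emph{system} consists of a tree $N\subseteq2^{<\alpha}$ and trees $N_r\subseteq E$ for $r\in R$, such that $N_{r'}\subseteq N_r$ whenever $r\leq r'$.

A \emph{scheme} for this system consists of nodes $u_\sigma\in N$, for $\sigma\in\bigcup_n\prod_{i\leq n}K_i$, that satisfy the following conditions:
\begin{itemize}
\item $u_\sigma\subseteq u_{\sigma'}$ whenever $\sigma\subseteq\sigma'$,
\item $u_{\sigma^\frown k}<u_{\sigma^\frown k'}$ whenever $k<k'$, where $\sigma$ may be empty,
\item $\bigcup_{n\geq1}u_{b\re n}\in N_{h(\chi\circ b)}$ for every $b\in P_\nu$ with no negative colors.
\end{itemize}

An \emph{obstruction} for this system consists of $K_n$-cuts $e_n$ and functions $c_n:2^\alpha\longrightarrow\omega^{<\omega}$, with $c_n$ constant on the fibers of $e_n$, that satisfy the following conditions for all $x\in2^\alpha$:
\begin{itemize}
\item the nodes $\varphi_{e_n}(x)$ are $\subseteq$-increasing,
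\item the strings $c_n(x)$ are $\subseteq$-increasing, with union $c(x)\in\omega^\omega$,
\item if $\varphi_{e_n}(x)\in N$ for all $n$, then $\bigcup_n\varphi_{e_n}(x)\notin N_{h(c(x))}$.
\end{itemize}
Here and below, $\subseteq$-increasing sequences may have repetitions.
\end{definition}

\begin{theorem}\label{dichotomy}
Assume that each $K_n$ is a gauge. Then, for sufficiently large $z$, every uniformly $\Sigma^1_1(z)$ system has a scheme or a $\Delta^1_1(z)$ obstruction.
\end{theorem}
\begin{proof}
Let $T$ be given by Theorem \ref{description}. Let $z$ be large enough for Section 4 and for all the gauges $K_n$. Assume also that $z$ computes codes for $h$, for the reductions between $h$ and $\Omega_T$, and for the embeddings in (K1) and (K2). We suppress $z$.

Let $C_r\subseteq X$ be the set of $\subseteq$-increasing sequences of elements of $N$ whose union is in $N_r$. Let $C'_r\subseteq C_r$ be given by Lemma \ref{kernel}. Consider the game whose round $n$ is played as follows, where $p_{-1}=\varnothing$.
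\begin{itemize}
\item Player I chooses a set $M_n\subseteq E$ that contains no copy of $K_n$.
\item Player II chooses a position $p_n\supsetneq p_{n-1}$.
\item Player I chooses $a(n)\in\omega$.
\end{itemize}
Player II wins if the last entry of $p_n$ is outside of $M_n$ for every $n$, and $\bigcup_np_n\in C'_{h(a)}$. This game is determined by Theorem \ref{quasiborel}.

First assume that Player II has a winning strategy. We will assign to each $\sigma\in\prod_{i<n}K_i$ a play of $n$ rounds that follows it. Given the play for $\sigma$, let $M$ be the set of last entries of the replies to all possible moves $M_n$. Since the strategy is winning, these entries are elements of $N$ that extend all earlier entries. The set $M$ contains a copy $(u_{\sigma^\frown k}:k\in K_n)$ of $K_n$, as otherwise Player I would win by playing $M$. To obtain the play for $\sigma^\frown k$, choose a move $M_n$ whose reply ends with $u_{\sigma^\frown k}$, and then let $a(n)=\max\{\chi(k),0\}$. The nodes $u_\sigma$ form a scheme.

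Now assume that Player I has a winning strategy. Given $y\in X$, let Player II always reply with the shortest initial segment $p_n\supsetneq p_{n-1}$ of $y$ whose last entry is outside of $M_n$. Let $D_n$ be the set of $y$ for which this first becomes impossible in round $n$. Outside of $\bigcup_nD_n$, the strategy produces $a(y)\in\omega^\omega$, which depends $\tau_d$-continuously on $y$ and satisfies $y\notin C'_{h(a(y))}$.

We will say that $(k,m,i)$ \emph{traps} a sequence of nodes $y$ if $i$ codes a $\Delta^1_1(y\re k)$ $K_m$-cut that splits every $y(j)$. Let $S$ be the $\Sigma^1_1$ set of all $\subseteq$-increasing sequences in $N$ that are not trapped.

We claim that each $S\cap D_n$ is nowhere dense. Let $B\subseteq S$ be a basic set that meets $D_n$. By shrinking $B$ around a point of $D_n$, we can assume that $B$ is basic at a position $p$ which determines $p_{n-1}$ and $M_n$. Then $D_n\cap X_p$ is $\tau_d$-closed, so it suffices to show that $B\nsubseteq D_n$. Otherwise $\{y(j):y\in B\text{ and }j\geq|p|\}$ is a $\Sigma^1_1(p)$ subset of $M_n\cap N$. Since $K_n$ is a gauge, some $\Delta^1_1(p)$ $K_n$-cut splits all of its elements, hence also their initial segments. So every $y\in B$ is trapped, and this contradiction proves the claim.

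It follows that $y\notin C_{h(a(y))}$ for all $y\in S$ outside of a meager set. Recall that the sets $C_r$ decrease as $r$ increases. So we can compose $a$ with a reduction of $h$ to $\Omega_T$, apply Theorem \ref{effective}, and compose the result with a reduction of $\Omega_T$ to $h$. This gives a $\Delta^1_1$ transducer $d$, now with values in $\omega^{<\omega}$, such that the $\Sigma^1_1$ set
$$
S'=\{y\in X:y\in C_{h(d(y))}\}
$$
misses $S$. So all elements of $S'$ are trapped. By Lemma \ref{selection}, there is a $\Delta^1_1$ set $W$ of triples $(p,m,i)$, each coding a $\Delta^1_1(p)$ $K_m$-cut, such that every $y\in S'$ is trapped by some $(k,m,i)$ with $(y\re k,m,i)\in W$.

List $\omega^3$ as $(k_n,m_n,i_n)$ with $k_n\leq n$. We recursively define cuts $f_n$ into $K_{m_0}\times\cdots\times K_{m_n}$, writing $y_x(n)=\varphi_{f_n}(x)$ and letting $f_{-1}(x)$ be the empty tuple. Set
$$
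f_n(x)=(f_{n-1}(x),e(x)),
$$
where $e$ is the cut coded by $(y_x\re k_n,m_n,i_n)$ if this triple is in $W$, and a fixed constant cut otherwise. Since $e$ depends only on $f_{n-1}(x)$, the function $f_n$ is a cut. Since $y_x(n)\supseteq\varphi_e(x)$, the cut $e$ does not split $y_x(n)$. Hence $y_x\notin S'$ for every $x$.

It remains to adjust the indices. By (K1) and (K2), there are $l_0<l_1<\cdots$ such that $K_{m_0}\times\cdots\times K_{m_n}\leq K_{l_n}$. For $l_n\leq l<l_{n+1}$, let $e_l$ be $f_n$ followed by an embedding into $K_l$, and let $c_l(x)=d(y_x\re(n+1))$. For $l<l_0$, let $e_l$ be constant and $c_l(x)=\varnothing$. This is a $\Delta^1_1$ obstruction.
\end{proof}

The next corollary shows that the assumption of Theorem \ref{dichotomy} always holds.

\begin{corollary}\label{gauges}
All the orders $K_{\nu,n}$ and $P_\nu$ are gauges.
\end{corollary}
\begin{proof}
We use induction on $\nu$. Each $K_{\nu,n}$ is a gauge by Lemma \ref{gaugebasic}. Let $M\subseteq2^{<\alpha}$ be a $\Sigma^1_1(z)$ set with no copy of $P_\nu$. We can assume that $M$ is a tree. Apply Theorem \ref{dichotomy} with $R=\{r\}$, $N=2^{<\alpha}$ and $N_r=M$. The elements of $P_\nu$ with no negative colors form an order isomorphic to $P_\nu$, so there is no scheme. Let $e=(e_n)$ be the $P_\nu$-cut given by a $\Delta^1_1(z)$ obstruction. For every $x$, either some $\varphi_{e_n}(x)$ has length $\alpha$ or the last condition on obstructions applies. In both cases $\varphi_e(x)\notin M$. So $e$ splits every element of $M$.
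\end{proof}

Only the following boldface consequence will be used later.

\begin{corollary}\label{boldface}
For every system of analytic trees there is an analytic set $N^*\subseteq E$ with the following two properties. First, for every $u\in N^*$ there is a scheme whose nodes extend $u$. Second, let $S\subseteq E\setminus N^*$ be Borel. Then there are a Borel set $Z\subseteq E\setminus N$ closed under extensions, and Borel functions $\varphi_n(u,x)\in E$ and $c_n(u,x)\in\omega^{<\omega}$ of $u\in S$ and $x\in[u]$, such that:
\begin{enumerate}
\item\label{bone} $u\subseteq\varphi_n(u,x)\subseteq\varphi_{n+1}(u,x)\subseteq x$, and the strings $c_n(u,x)$ increase to some $c(u,x)\in\omega^\omega$,
\item\label{btwo} $\varphi_n(u,\cdot)$ and $c_n(u,\cdot)$ are constant on each cone $[\varphi_n(u,x)]$,
\item\label{bthree} the range of $\varphi_n(u,\cdot)$ embeds in $K_n$,
\item\label{bfour} if $\varphi_n(u,x)\notin Z$ for all $n$, then $\bigcup_n\varphi_n(u,x)\notin N_{h(c(u,x))}$.
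\end{enumerate}
\end{corollary}
\begin{proof}
Fix a sufficiently large $z$ such that the system is uniformly $\Sigma^1_1(z)$. Given $u$, consider the system in which $N$ is replaced by the tree of its nodes that are $\subseteq$-comparable with $u$. Let $N^*$ be the set of $u$ for which this system has no $\Delta^1_1(z,u)$ obstruction. Being an obstruction is $\Pi^1_1$ in the codes, so $N^*$ is analytic. For $u\in N^*$, Theorem \ref{dichotomy} gives a scheme. Its first-level nodes are pairwise $\subseteq$-incomparable and all comparable with $u$, so they extend $u$.

By Novikov's theorem, we can choose codes of obstructions for $u\in S$ in a Borel way. Let $\varphi_n(u,x)=u\cup\varphi_{e_n}(x)$ and $c_n(u,x)=c_n(x)$, using the obstruction for $u$. Conditions (\ref{bone}) to (\ref{bthree}) are clear. Since $N$ and the $N_r$ are trees, the analytic set of pairs $(u,x)$ with $\bigcup_n\varphi_n(u,x)\in N_{h(c(u,x))}$ is covered by the coanalytic sets $\varphi_n^{-1}[E\setminus N]$. So it is covered by Borel subsets $B_n$ of these sets. Separate $\bigcup_n\varphi_n[B_n]$ from $N$ by a Borel set, and let $Z$ be its closure under extensions. Then $Z$ is Borel because $\alpha$ is countable, and (\ref{bfour}) holds.
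\end{proof}

\section{Terms}

Fix a countable bqo $Q$ with $0\notin Q$. We will now introduce names for the orders of Theorem \ref{structureintro}. Comparing structures through the terms that generate them is a standard technique (see \cite{laver}, \cite{pouzet} and \cite{mckay}).

\begin{definition}
The \emph{terms} and the relation $\sqsubseteq$ between them are defined by simultaneous recursion. There are three kinds of terms.
\begin{itemize}
\item The \emph{atoms} are $0$ and the elements of $Q$.
\item A \emph{sum} is a formal expression $\sum_{i\in L}t_i$, where $L$ is a linear order on a non-empty subset of $\omega$ and the $t_i$ are terms. Its \emph{components} are the $t_i$.
\item A \emph{shuffle} of \emph{index} $\nu<\omega_1$ is a formal expression $\Sh_\nu(R,h)$, where $R$ is a non-empty countable set of terms and $h:\omega^\omega\longrightarrow(R,\sqsubseteq)$ is Borel and non-selfdual. Its \emph{components} are the elements of $R$.
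\end{itemize}
We declare $t\sqsubseteq s$ if one of the following conditions holds:
\begin{itemize}
\item[(a)] $t$ and $s$ are atoms, and either $t=0$ or $t\leq s$ in $Q$,
\item[(b)] $t\sqsubseteq s'$ for some component $s'$ of $s$,
\item[(c)] $t=\sum_{i\in L}t_i$, $s=\sum_{j\in M}s_j$, and there is an embedding $f:L\longrightarrow M$ with $t_i\sqsubseteq s_{f(i)}$ for all $i$,
\item[(d)] $t=\Sh_\nu(R,h)$, $s=\Sh_\mu(R',g)$, every element of $R$ is $\sqsubseteq$ some element of $R'$, and either $\nu<\mu$, or $\nu=\mu$ and $h\leq_\Lip g$.
\end{itemize}
\end{definition}

The \emph{rank} of a term is the least ordinal above the ranks of its components. Induction on the rank of $s$ shows that $s\sqsubseteq s$, that $t'\sqsubseteq t\sqsubseteq s$ implies $t'\sqsubseteq s$, and that $t\sqsubseteq s$ implies that the rank of $t$ is at most that of $s$. The composition of strategies in the next proof is taken from \cite{ems}.

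\begin{theorem}\label{termsbqo}
The terms are better-quasi-ordered by $\sqsubseteq$.
\end{theorem}
\begin{proof}
Suppose not. Let $f$ be given by Theorem \ref{minimalbad}, where $\prec$ is the transitive closure of ``is a component of''. We will reach a contradiction by finding, after shrinking the domain, a bad array $g$ such that each $g(I)$ is a component of $f(I)$. By the Galvin--Prikry theorem, we can assume that all values of $f$ are of the same kind. They are not atoms, because $Q$ is a bqo. If they are sums, then Theorem \ref{witness} gives $g$.

So let $f(I)=\Sh_{\nu_I}(R_I,h_I)$. By the Galvin--Prikry theorem, we can assume that $\nu_I\leq\nu_{I^-}$ for all $I$. We can also assume that the statement ``some element of $R_I$ is below no element of $R_{I^-}$'' holds for all $I$ or for no $I$. In the first case, let $g(I)$ be such an element. In the second case, $h_I\not\leq_\Lip h_{I^-}$ for all $I$. So Player I has a winning strategy $\sigma_I$ in the game from the proof of Lemma \ref{lipschitz}. Define $a_I(n)=\sigma_I(a_{I^-}\re n)$ by recursion on $n$, for all $I$ at once, and let $g(I)=h_I(a_I)$. In both cases $g(I)\not\sqsubseteq g(I^-)$. If the choices depend only on the pair $(f(I),f(I^-))$, then $g$ is an array.
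\end{proof}

A \emph{$\nu$-tree} is a non-empty set $\TT$ of finite sequences, closed under initial segments, in which the immediate successors of each sequence of length $n$ carry a linear order that embeds in $K_{\nu,n}$. Let $\partial\TT$ be the set of its terminal sequences and infinite branches, ordered lexicographically. Let $\TT_\nu$ be the $\nu$-tree of all $\sigma\in\bigcup_n\prod_{i<n}K_{\nu,i}$ in which only the last entry may have a negative color.

\begin{definition}
The $Q$-labeled order $|t|$ named by a term $t$ is defined as follows. The order $|0|$ is empty, $|q|$ is a point with label $q$, and $|\sum_{i\in L}t_i|=\sum_{i\in L}|t_i|$. Given $t=\Sh_\nu(R,h)$, fix a list $R=\{r_{-1},r_{-2},\ldots\}$, possibly with repetitions. Set $|t|=\sum_{b\in\partial\TT_\nu}M_b$, where $M_b=|r_i|$ if $b$ is terminal and its last entry has color $i$, and $M_b=|h(\chi\circ b)|$ if $b$ is infinite.
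\end{definition}

By induction, every $|t|$ is isomorphic to a Borel order with a Borel labeling. The next lemma is our means of turning reductions into embeddings.

\begin{lemma}\label{universal}
Let $t=\Sh_\nu(R,h)$, let $\TT$ be a $\nu$-tree, and let $d$ assign a natural number to each non-empty non-terminal element of $\TT$. Let $M_b$ for $b\in\partial\TT$ be labeled orders that satisfy the following conditions:
\begin{itemize}
\item if $b$ is terminal, then $M_b\leq|r|$ for some $r\in R$,
\item if $b$ is infinite, then $M_b\leq|h(d(b\re1),d(b\re2),\ldots)|$.
\end{itemize}
Then $\sum_{b\in\partial\TT}M_b\leq|t|$.
\end{lemma}
\begin{proof}
We can assume that $\TT\neq\{\varnothing\}$. For terminal $b$, choose $d(b)<0$ with $M_b\leq|r_{d(b)}|$. Using (K4) level by level, embed $\TT$ into $\TT_\nu$ so that the image of each non-empty $\sigma$ ends with an entry of color $d(\sigma)$. Then embed each $M_b$ into the summand at the image of $b$.
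\end{proof}

\begin{corollary}\label{sound}
If $t\sqsubseteq s$ then $|t|\leq|s|$.
\end{corollary}
\begin{proof}
We use induction on the rank of $s$. Only (d) needs an argument. If $\nu=\mu$, apply Lemma \ref{universal} to $\TT_\nu$, where $d(\sigma)$ is the last digit that the reduction outputs on input $\chi\circ\sigma$. If $\nu<\mu$, then $\partial\TT_\nu\leq P_\nu\leq K_{\mu,n}$ for some $n$. Apply Lemma \ref{universal} to a $\mu$-tree with a single sequence of each length up to $n$, followed by terminal sequences ordered like $\partial\TT_\nu$.
\end{proof}

Given a finite set $F$ of terms, let $\Forb(F)$ be the set of terms $s$ such that $t\not\sqsubseteq s$ for all $t\in F$. Let $\Sh_\nu(s)$ denote the shuffle of index $\nu$ whose only component is $s$. Notice that $P_\nu\times|s|\leq|\Sh_\nu(s)|$ by Lemma \ref{universal}.

\begin{lemma}\label{smallsums}
Assume that $F$ contains no sums and no shuffles of index less than $\nu$. Let $R\subseteq\Forb(F)$ be countable and non-empty, and let $n\in\omega$. Then there is $s\in\Forb(F)$ such that $\sum_{i\in L}M_i\leq|s|$ whenever $L\leq K_{\nu,n}$ and each $M_i$ embeds in $|r|$ for some $r\in R$.
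\end{lemma}
\begin{proof}
Form an $\omega$-sum that lists $R$, and then a $\QQQ$-sum of copies of it. If $\nu>0$, apply $\Sh_{\nu_n}(\cdot)$ to the result $n+1$ times. At each step, an element of $F$ could be below the new term only through (b). So we never leave $\Forb(F)$.
\end{proof}

\section{The bounding theorem}

Fix an analytic set $A\subseteq2^\alpha$ and a Borel function $\lambda:2^\alpha\longrightarrow Q$. Given a node $u$, let $A_u$ be the order $A\cap[u]$ labeled by $\lambda$. We begin by attaching to each term $t$ an analytic tree $E_t$, which will stand in for the set of $u$ such that $|t|\leq A_u$.
\begin{itemize}
\item Let $E_0=E$. For $q\in Q$, let $u\in E_q$ if $q\leq\lambda(x)$ for some $x\in A_u$.
\item For $t=\sum_{i\in L}t_i$, let $u\in E_t$ if there is a copy $(u_i:i\in L)$ of $L$ above $u$ with $u_i\in E_{t_i}$ for all $i$.
\item For $t=\Sh_\nu(R,h)$, consider the system given by
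$$
N=2^{<\alpha}\cap\bigcap_{r\in R}E_r\qquad\text{and}\qquad N_r=\bigcup\{E_{r'}:r'\in R\text{ and }r\sqsubseteq r'\}.
$$
Since $R$ is a bqo by Theorem \ref{termsbqo}, we can fix $N^*$ as in Corollary \ref{boldface}. Let $E_t$ be the tree generated by $N^*$.
\end{itemize}

\begin{lemma}\label{realize}
If $u\in E_t$ then $|t|\leq A_u$.
\end{lemma}
\begin{proof}
We use induction on $t$. Atoms and sums are clear. For $t=\Sh_\nu(R,h)$, take a scheme above $u$, and set $u_b=\bigcup_{n\geq 1}u_{b\re n}$ for infinite $b$. Then $(u_b:b\in\partial\TT_\nu)$ is a copy of $\partial\TT_\nu$. We have $u_b\in N$ if $b$ is terminal, and $u_b\in N_{h(\chi\circ b)}$ otherwise. By the inductive hypothesis and Corollary \ref{sound}, the summand of $|t|$ at $b$ embeds in $A_{u_b}$.
\end{proof}

Given a finite set $F$ of terms, let $E_F=\bigcup_{t\in F}E_t$. An \emph{$F$-bound} on a Borel set $S\subseteq E$ is a function $s:S\longrightarrow\Forb(F)$, with countable range and Borel fibers, such that $A_u\leq|s(u)|$ for all $u\in S$.

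\begin{theorem}\label{bounding}
Let $F$ be a finite set of terms, and let $S\subseteq E\setminus E_F$ be Borel. Then there is an $F$-bound on $S$.
\end{theorem}
\begin{proof}
By Theorem \ref{termsbqo}, we can use induction on $\Forb(F)$ with respect to inclusion. We can assume that $S\neq\varnothing$, so that $0\notin F$ and $0\in\Forb(F)$. Since $E_F$ is a tree, no extension of an element of $S$ is in $E_F$. After discarding redundant elements, we can assume that $F$ is an antichain. Comparing ranks then shows that all components of elements of $F$ belong to $\Forb(F)$. We will repeatedly use the following fact.
\begin{itemize}
\item[$(*)$] Let $F'\subseteq\Forb(F)$ be finite, and let $S'\subseteq E\setminus E_{F\cup F'}$ be Borel. If $F'\neq\varnothing$ or $S'\subseteq2^\alpha$, then there is an $(F\cup F')$-bound on $S'$.
\end{itemize}
When $F'\neq\varnothing$, this is the inductive hypothesis. Otherwise, send $x\in S'$ to $\lambda(x)$ if $\lambda(x)\in\Forb(F)$, and to $0$ if not. In the latter case $x\notin A$, because $x\notin E_F$.

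\smallskip
\noindent\textbf{Case 1:} $F$ contains only atoms.

Let $r$ be an $\omega$-sum that lists the atoms in $\Forb(F)$. For $u\in S$, all labels in $A_u$ belong to $\Forb(F)$. So $A_u\leq2^\alpha\times|r|\leq|\Sh_\alpha(r)|$ by (K3), and $\Sh_\alpha(r)\in\Forb(F)$.

\smallskip
\noindent\textbf{Case 2:} $F$ contains a sum.

Let $R$ be the set of all components of sums in $F$. Consider the following property of a family $(B_r:r\in R)$ of sets of nodes.
\begin{itemize}
\item[$(\dagger)$] There are no $u\in S$, $\sum_{i\in L}t_i\in F$ and copy $(u_i:i\in L)$ of $L$ above $u$ such that $u_i\in B_{t_i}$ for all $i$.
\end{itemize}
It holds for $(E_r:r\in R)$. By reflection, it holds for some Borel sets $B_r\supseteq E_r$. Replace each $B_r$ by the largest tree inside it, and let $N=2^{<\alpha}\cap\bigcap_rB_r$. By $(\dagger)$, the tree $N$ contains no copy of $\QQQ$ above any $u\in S$. So each $\Phi(N,u)$ is scattered and countable by Lemma \ref{frontier}. By the Lusin--Novikov theorem, these sets can be enumerated in a Borel way, and $V=\bigcup_{u\in S}\Phi(N,u)$ is Borel.

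For $v\in V$, let $R_v=\{r\in R:v\notin B_r\}$. Let $F_v$ be the first finite subset of $R_v$, in a fixed list of the finite subsets of $R$, such that each element of $R_v$ is above an element of $F_v$. The function $v\mapsto F_v$ is Borel, and $F_v=\varnothing$ only if $v\in2^\alpha$. Applying $(*)$ to each of its fibers gives an $F$-bound $v\mapsto s_v$ on $V$ such that
$$
r\in R\text{ and }r\sqsubseteq s_v\quad\Longrightarrow\quad v\in B_r.
$$

Set $s(u)=\sum_{v\in\Phi(N,u)}s_v$, so that $A_u\leq|s(u)|$. No $t\in F$ is below $s(u)$ through (b), because each $s_v\in\Forb(F)$. No $t\in F$ is below $s(u)$ through (c), by $(\dagger)$. By Lemma \ref{countablymany}, the sums $s(u)$ fall into countably many equimorphism classes as orders labeled by terms. This partitions $S$ into countably many analytic sets, which must then be Borel. Using a single value of $s$ on each of them gives an $F$-bound.

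\smallskip
\noindent\textbf{Case 3:} $F$ contains a shuffle but no sums.

Let $\nu$ be the least index of a shuffle in $F$, and let $t_j=\Sh_\nu(R_j,h_j)$ for $j<k$ be the shuffles of this index in $F$. We will find a single term that bounds $A_u$ for all $u\in S$.

For each $j$, Corollary \ref{boldface} gives $Z^j$, $\varphi^j_n$ and $c^j_n$. The range of $\bigcup_{j<k}\varphi^j_n(u,\cdot)$ embeds in $(K_{\nu,n})^k$. So we can adjust the indices as at the end of the proof of Theorem \ref{dichotomy}, starting with the constant value $u$. This gives a single sequence of functions $\varphi_n$ that satisfies conditions (\ref{bone}) to (\ref{bthree}) of Corollary \ref{boldface} with each of the reindexed sequences $(c^j_n)$. Let $Z=\bigcup_jZ^j$. Since each $Z^j$ is closed under extensions and each $E_r$ is a tree,
\begin{equation}\label{limit}
\text{if }\varphi_n(u,x)\notin Z\text{ for all }n\text{, then }\bigcup_n\varphi_n(u,x)\notin E_{h_j(c^j(u,x))}\text{ for all }j<k.
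\end{equation}

Every $v\in Z$ has length $\alpha$ or lies outside of $E_r$ for some $r\in\bigcup_jR_j$. By Novikov's theorem and $(*)$, there is a countable $R\subseteq\Forb(F)$ with $0\in R$ such that
\begin{equation}\label{stop}
\text{if }v\in Z\text{ extends an element of }S\text{, then }A_v\leq|r|\text{ for some }r\in R.
\end{equation}

Let $Y_n$ be the set of pairs $(u,v)$ such that $u\in S$ and $v\notin Z$ is in the range of $\varphi_n(u,\cdot)$. It is Borel, because membership in this range can be tested at the least point of $[v]$. There are natural Borel maps $\pi_n:Y_{n+1}\longrightarrow Y_n$, and we can view $c^j_n$ as a function on $Y_n$. Let $Y$ be the inverse limit of the $Y_n$. Each $y=((u,v_n):n\in\omega)\in Y$ determines a node $v(y)=\bigcup_nv_n$ and points $c^j(y)\in\omega^\omega$. Applying (\ref{limit}) to any $x\supseteq v(y)$ shows that $v(y)\notin E_{h_j(c^j(y))}$ for all $j$.

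Partition $Y$ into countably many Borel sets according to the value of $F'=\{h_j(c^j(y)):j<k\}$. Separate the image of each piece under $v$ from $E_{F\cup F'}$ by a Borel set, and apply $(*)$. After enlarging $R$ inside $\Forb(F)$ by countably many terms, we obtain a Borel function $g:Y\longrightarrow R$ such that
\begin{equation}\label{branch}
A_{v(y)}\leq|g(y)|\quad\text{and}\quad h_j(c^j(y))\not\sqsubseteq g(y)\quad\text{for all }y\in Y\text{ and }j<k.
\end{equation}

Next, we move $g$ to the Baire space. Recursively give each $Y_n$ a zero-dimensional Polish topology, with the same Borel sets, so that all the maps $\pi_n$ and $c^j_n$ are continuous. Then each $c^j:Y\longrightarrow\omega^\omega$ is continuous. View each $Y_n$ as a closed subset of $\omega^\omega$. Identify $(\omega^\omega)^\omega$ with $\omega^\omega$ through a pairing function with $\langle i,m\rangle\geq i$, so that $Y$ becomes a closed subset of $\omega^\omega$.

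The first $n+1$ digits of a point only involve its coordinates $0,\ldots,n$. So each $w\in Y_n$, together with its images in $Y_0,\ldots,Y_{n-1}$, determines a string $\sigma(w)\in\omega^{n+1}$. Since the $Y_n$ are closed and the $\pi_n$ are continuous, a point of $\omega^\omega$ belongs to $Y$ whenever all of its non-empty initial segments have the form $\sigma(w)$.

We will say that $p\in\omega^{n+1}$ is \emph{bounded} if there is $s\in\Forb(F)$ such that $A_v\leq|s|$ for all $(u,v)\in Y_n$ with $\sigma(u,v)=p$. The empty string is \emph{bounded} if there is $s\in\Forb(F)$ such that $A_u\leq|s|$ for all $u\in S$. We have to show that the empty string is bounded.

If $p^\frown m$ is bounded for all $m$, then so is $p$. Indeed, each order to be bounded for $p$ is a sum of orders $A_{v'}$, where $v'$ runs through part of the range of $\varphi_{|p|}(u,\cdot)$. Each of these $v'$ is either in $Z$, or satisfies $\sigma(u,v')=p^\frown m$ for some $m$. So (\ref{stop}) and Lemma \ref{smallsums} apply.

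Suppose that the empty string is not bounded. Then there is $a\in\omega^\omega$ with no bounded initial segments. Non-empty strings that are not of the form $\sigma(w)$ are vacuously bounded, so $a\in Y$. Let $\rho:\omega^\omega\longrightarrow Y$ be a retraction. By Theorem \ref{local}, there is $p=a\re(n+1)$ such that $f=(g\circ\rho)_p$ is non-selfdual. Let $s=\Sh_\nu(R,f)$. We will reach a contradiction by showing that $s$ witnesses that $p$ is bounded.

First we check that $s\in\Forb(F)$. Suppose that $t\in F$ and $t\sqsubseteq s$. Since $R\subseteq\Forb(F)$, this holds through (d). By the minimality of $\nu$, we have $t=t_j$ and $h_j\leq_\Lip f$ for some $j$. So there is a continuous $\psi:\omega^\omega\longrightarrow Y$ with $h_j(b)\sqsubseteq g(\psi(b))$ for all $b$. Since $h_j$ is non-selfdual, there is $b$ such that
$$
h_j(c^j(\psi(b)))\sqsubseteq h_j(b)\sqsubseteq g(\psi(b)).
$$
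This contradicts (\ref{branch}).

Finally, fix $(u,v)\in Y_n$ with $\sigma(u,v)=p$. The function $b\mapsto f(b(n+1),b(n+2),\ldots)$ is Wadge reducible to $f$, and it agrees with $g$ on the elements of $Y$ that extend $p$. By Lemma \ref{lipschitz}, there is $\theta$ such that $\theta(b)(m)$ depends only on $b\re(m+1)$, and $g(y)\sqsubseteq f(\theta(y))$ for all $y\in Y$ extending $p$.

Let $\TT$ consist of the sequences $(\varphi_i(u,x):i<m)$, for $x\in[v]$ and $m\in\omega$, in which only the last entry may belong to $Z$. This is a $\nu$-tree, and $A_v$ is a sum indexed by $\partial\TT$. The terminal summands are covered by (\ref{stop}). Each infinite branch corresponds to some $y\in Y$ extending $p$, and its summand is $A_{v(y)}\leq|f(\theta(y))|$. Each non-terminal sequence of length $m+1$ corresponds to some $w\in Y_m$, and we assign to it the digit in place $m$ that $\theta$ outputs on input $\sigma(w)$. Lemma \ref{universal} now shows that $A_v\leq|s|$.
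\end{proof}

\section{The main results}

Given a bqo $Q$, an \emph{analytic $Q$-labeled order} will be an analytic suborder of a Borel linear order $L$, labeled by a function $L\longrightarrow Q$ with countable range and Borel fibers. Theorems \ref{structureintro} and \ref{mainintro} are the special cases of the next two results in which $Q$ has one element.

\begin{theorem}\label{structure}
Let $Q$ be a countable bqo. Then every analytic $Q$-labeled order $A$ is equimorphic to $|t|$ for some term $t$.
\end{theorem}
\begin{proof}
By Theorem \ref{hmstheorem}, we can assume that $A$ is as in Section 8. Suppose that the conclusion fails. We recursively choose terms $s_n$ such that $A\leq|s_n|$, and hence $|s_n|\not\leq A$. Given $F=\{s_m:m<n\}$, Lemma \ref{realize} shows that the empty node is not in $E_F$. By Theorem \ref{bounding} with $S=\{\varnothing\}$, there is $s_n\in\Forb(F)$ such that $A\leq|s_n|$. In the end $s_m\not\sqsubseteq s_n$ whenever $m<n$, which contradicts Theorem \ref{termsbqo}.
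\end{proof}

\begin{corollary}\label{main}
Let $Q$ be a bqo. Then the analytic $Q$-labeled orders are better-quasi-ordered by embeddability.
\end{corollary}
\begin{proof}
An array involves only countably many orders, so we can assume that $Q$ is countable. Use Theorem \ref{structure} to replace each of these orders by a term. By Corollary \ref{sound}, a bad array of orders would become a bad array of terms, contradicting Theorem \ref{termsbqo}.
\end{proof}

\begin{corollary}\label{count}
There are exactly $\aleph_1$ Borel linear orders up to equimorphism.
\end{corollary}
\begin{proof}
The countable ordinals give the lower bound. For the upper bound, let $Q$ have one element. We will show by induction on $\xi<\omega_1$ that there are at most $\aleph_1$ terms of rank $\xi$ up to $\sqsubseteq$-equivalence. Write a set of representatives for the terms of lower rank as an increasing union of $\omega_1$ countable sets. Every term of rank $\xi>0$ is equivalent to one whose components lie in one of these sets. So it suffices to count the terms with components in a fixed countable bqo $R$.

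Embeddability of countable $R$-labeled orders is an analytic well-quasi-order. If it had more than $\aleph_1$ classes, then Burgess's theorem \cite{burgess} would give a Cantor set of pairwise inequivalent orders. By Galvin's theorem (see \cite[Section 19.B]{kechris}), we could assume that embeddability fails in the same direction for all lexicographically increasing pairs from this set. This is impossible in a well-quasi-order. So there are at most $\aleph_1$ sums.

By Lemma \ref{lipschitz}, a shuffle is determined up to equivalence by its index, the downward closed subset of $R$ generated by its components, and the Wadge degree of its function. By Theorem \ref{description}, it remains to count the degrees of the functions $\Omega_T$. For $T=(\eta,T_*,(T_n))$, this degree is determined by $\eta$, the degree of $\Omega_{T_*}$, and the downward closed set that the degrees of the $\Omega_{T_n}$ generate among the degrees given by descriptions of lower rank. Since the degrees form a bqo by Theorem \ref{local}, induction on the rank of $T$ shows that there are at most $\aleph_1$ of them.
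\end{proof}

\end{document}
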